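\documentclass{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{propn}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

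\title{Additive Group Actions on Hilbert and Quot Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Hilbert scheme of a projective space can be reduced to its
lexicographic point by finitely many actions of the additive group, defined by
differential operators. The same holds for the Quot schemes of split bundles
and of the bundles of differential forms. Consequently each of these schemes
has class $1$ modulo the affine line, has $1$ modulo $q$ points over
$\mathbb F_q$, has no cohomology of Hodge type $(a,0)$ in positive degree, and
has a contractible Berkovich space. In particular, a question of Ramkumar on
the connectedness of Quot schemes is settled for all bundles of forms,
including the tangent bundle. A Macaulay theorem for Koszul cycles is also
obtained.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=\Bbbk[x_1,\ldots,x_n]$, $n\geq 1$, be a standard graded polynomial ring
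over a field $\Bbbk$, and let $\PP=\Proj S$. R.~Hartshorne~\cite{Har66} proved
that the Hilbert scheme of subschemes of $\PP$ with a given Hilbert polynomial
is connected. K.~Pardue~\cite{Par96} extended this to Quot schemes of split
bundles, and to the schemes of graded submodules of a free $S$-module with a
given Hilbert function; I.~Peeva and M.~Stillman~\cite{PS05} found another
proof for ideals. The last two arguments join any point, by a chain of rational
curves, to the lexicographic point provided by the theorems of
F.~Macaulay~\cite{Mac27} and H.~Hulett~\cite{Hul95}. Few other properties are
known to be shared by all Hilbert schemes. The lexicographic point is
smooth~\cite{RS97} and lies within a bounded distance of every
component~\cite{Ree95}, and G.~Gotzmann~\cite{Got90} showed that complex
Hilbert schemes of curves are simply connected. On the other hand, the
singularities of Hilbert schemes are arbitrary~\cite{Vak06}, and their
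components can be irrational~\cite{FPS24}.

A \emph{smooth} projective variety whose points are joined by chains of
rational curves has no holomorphic forms of positive degree and, by a theorem
of H.~Esnault~\cite{Esn03}, has $1$ modulo $q$ points over $\mathbb F_q$. For
singular varieties there are no such conclusions; they fail already for a
Hilbert scheme over a Clements--Lindstr\"om ring (Example~\ref{ex:triangle}).
This leads to the following question.

\begin{question}\label{qn:main}
Let $X$ be a non-empty Hilbert scheme of $\PP$. Is $\#X(\mathbb F_q)\equiv 1
\pmod q$? Is the cohomology of $X(\mathbb C)$ in positive degrees free of
classes of Hodge type $(a,0)$, $a \geq 0$?
\end{question}

We know of no earlier result on this for arbitrary Hilbert polynomials. Two
related problems were recently posed by R.~Ramkumar~\cite[Section~1]{Ram26}:
\begin{enumerate}
\item Compute the classes of the Quot schemes of split bundles on $\PP$ in the
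Grothendieck ring of varieties.
\item Determine when the Quot schemes of a vector bundle on $\PP$ are connected.
\end{enumerate}
He shows that connectedness holds for the tangent bundle of $\PP^2$, and that it
fails for another bundle of rank two on $\PP^2$.

We answer Question~\ref{qn:main} affirmatively, for Hilbert schemes and for the
Quot schemes of all split bundles and all the bundles $\Omega^r_\PP$. This
solves~(i) modulo the class of the affine line. It solves~(ii) for the bundles
of forms, hence for the tangent bundle, in every dimension and characteristic.
We do not compute the classes themselves, nor classify all bundles in~(ii).

These results come from a structure theorem (Theorem~\ref{thm:main}): each of
the schemes above has a chain of closed subvarieties
$X_{\mathrm{red}}=Z_0\supseteq Z_1\supseteq\cdots\supseteq Z_l$, ending at the
lexicographic point, such that the additive group acts on $Z_j$, preserves
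$Z_{j+1}$, and has no fixed point outside $Z_{j+1}$. Most of the actions are
not changes of coordinates. They send a submodule $M$ to $(1+tD)M$, where $D$ is
a differential operator of higher order, and they exist only on the locus left
over by the previous steps.

The comparison of a variety with the fixed locus of an additive group goes back
to G.~Horrocks~\cite{Hor69} and A.~Bia\l ynicki-Birula~\cite{BB73}, and was
used by J.~Fogarty~\cite{Fog68} for Hilbert schemes of points. W.~Hu~\cite{Hu09}
applied it to the virtual Hodge numbers of Chow varieties, on which the
unitriangular group has a single fixed point. On a Hilbert scheme that group
usually has many. Linear automorphisms of $S$ that are not ring maps, but carry
certain ideals to ideals, are familiar as distractions of monomial
ideals~\cite{Par96,BCR05}. G.~Caviglia and M.~Kummini~\cite[Section~3]{CK13}
apply them to ideals that are graded by the degree in one variable, and study
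such ideals through their coefficients; our induction on $n$ uses the same
decomposition. The operators $1+tD$ require no additional grading, and so act
on entire closed subvarieties.

Section~\ref{sec:gen} derives the consequences of having such a chain, and
Section~\ref{sec:quot} constructs it. The applications are
Theorem~\ref{thm:sheaves}, which contains the answers described above;
Theorem~\ref{thm:strata}, on the loci with given Betti numbers and local
cohomology; and Theorem~\ref{thm:macaulay}, a common generalization of the
theorems of Macaulay and Kruskal--Katona. Two lemmas on the operators $1+tD$
are postponed to Section~\ref{sec:ops}.

\subsection*{Notation and terminology}
We assume that $\Bbbk$ is perfect. Our modules and operators are defined over
the prime field, so the general case follows by base change. A \emph{variety}
is a reduced separated $\Bbbk$-scheme of finite type, possibly reducible. Its
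\emph{points} are $\bar\Bbbk$-points, and we suppress the extension of scalars.
We write $|V|$ for the dimension of a vector space $V$, and
$\mathfrak m=(x_1,\ldots,x_n)$.

Let $F$ be a finitely generated graded $S$-module and
$h:\mathbb Z\to\mathbb N$ a function. The graded submodules $M\subseteq F$ with
$|M_d|=h(d)$ for all $d$ are parametrized by a closed subscheme of a finite
product of Grassmannians of the $F_d$~\cite[Sections~2, 3 and~6]{HS04}. We
denote the underlying variety by $Q(F,h)$. Let $\mathcal F$ be the sheaf
associated with $F$, and $P$ a polynomial. By Grothendieck's construction,
\begin{equation}\label{eq:quot}
\Quot^P(\mathcal F)_{\mathrm{red}}=Q(F,h),
\end{equation}
where $h(d)=0$ for $d<d_0$ and $h(d)=|F_d|-P(d)$ for $d\geq d_0$, with $d_0$
sufficiently large.

For $0\leq m\leq n$, let $C^m=S\otimes\bigwedge(e_1,\ldots,e_m)$ be the Koszul
complex on $x_1,\ldots,x_m$, with $\deg e_i=1$. Its differential is
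$\kappa=\sum_i x_i\iota_i$, where $\iota_i$ is the contraction dual to $e_i$.
For a set $A$ of indices, $e_A$ and $\iota_A$ denote the products taken in
increasing order. Put $B^m_r=\kappa(C^m_{r+1})$. Thus
$B^m_0=(x_1,\ldots,x_m)$, and $B^m_r=0$ for $r\geq m$. For $r\geq 1$, $B^m_r$ is
the module of $r$-cycles, and there is an exact sequence
\begin{equation}\label{eq:koszul}
0\longrightarrow B^{m-1}_r\longrightarrow B^m_r
\stackrel{\iota_m}{\longrightarrow}B^{m-1}_{r-1}(-1)\longrightarrow 0.
\end{equation}
The sheaf associated with $B^n_r$ is $\Omega^r_\PP$.

\begin{defn}\label{defn:lex}
Order the monomials of each degree lexicographically, starting from the power
of $x_1$. A free module with homogeneous basis $f_1,f_2,\ldots$, where
$\deg f_1\leq\deg f_2\leq\cdots$, has the $\Bbbk$-basis $uf_j$, $u$ a monomial;
order it first by $j$ and then by $u$. By~\eqref{eq:koszul} and induction,
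$B^m_r$ has the $\Bbbk$-basis $u\,\kappa(e_A)$, where
$A\subseteq\{1,\ldots,m\}$ has $r+1$ elements and $u$ is a monomial in
$x_{\min A},\ldots,x_n$; order it first by $A$, colexicographically, and then
by $u$. In both cases a submodule is \emph{lexicographic} if each of its graded
components is spanned by an initial segment. It is determined by its Hilbert
function.
\end{defn}

\begin{defn}
The \emph{type} of a graded submodule $M$ of a free module $F$ is the
collection of all the numbers $|\Tor^S_i(\Bbbk,M)_j|$ and
$|H^i_{\mathfrak m}(F/M)_j|$.
\end{defn}

\section{Generalities}\label{sec:gen}

An action of $\Ga^s$ on a projective variety $Z$ will be called \emph{linear}
if $Z$ embeds equivariantly in the projective space of a finite-dimensional
representation.

\begin{defn}\label{defn:collapse}
A projective variety $Z$ \emph{collapses} to a closed subvariety $Z'$ if there
are closed subvarieties $Z=Z_0\supseteq\cdots\supseteq Z_l=Z'$ and, for each
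$j<l$, a linear action of $\Ga$ on $Z_j$ that preserves $Z_{j+1}$ and has all
its fixed points in $Z_{j+1}$. A locally closed subvariety $Y\subseteq Z$ is
\emph{invariant} if $Y\cap Z_j$ is preserved by the action on $Z_j$, for each
$j<l$.
\end{defn}

\begin{remark}\label{rem:basic}
\begin{enumerate}
\item Every orbit closure contains a fixed point. Hence every point of $Z$ is
joined to $Z'$ by a chain of rational curves, and $Z'\neq\emptyset$ if
$Z\neq\emptyset$.
\item If $Z$ collapses to $Z'$ and $Y$ is projective, then $Z\times Y$ collapses
to $Z'\times Y$.
\item If $\Ga^s$ acts linearly on $Z$, then $Z$ collapses to any stable closed
subvariety $Z'$ containing the fixed points. Take for $Z_j$ the union of $Z'$
and the fixed locus of the first $j$ factors.
\end{enumerate}
\end{remark}

By a \emph{cylinder} we mean a variety isomorphic to $\Aff^1\times Y'$ for some
variety $Y'$. The next lemma rests on the standard local slice argument
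(see~\cite[Chapter~I]{Miy78}), which we recall in order to cover all
characteristics.

\begin{lemma}\label{lemma:cyl}
Suppose that $Z$ collapses to a $\Bbbk$-point $L$, and let $Y$ be invariant.
Then $Y\smallsetminus\{L\}$ has a finite filtration by closed subvarieties whose
successive differences are cylinders.
\end{lemma}

\begin{proof}
Consider the pieces $Y\cap(Z_j\smallsetminus Z_{j+1})$. By Noetherian induction,
it is enough to find a non-empty stable open cylinder in any non-empty stable
locally closed subvariety $V$ of a projective space on which $\Ga$ acts
linearly, provided that $V$ has no fixed points. Let $V_1$ be an irreducible
component of $\overline V$; it is stable. In its homogeneous coordinate ring,
the ideal of $\overline V\smallsetminus V$ and of the other components is
non-zero and stable, so it contains a non-zero invariant form of positive
degree. Inverting this form gives a stable open subset $\Spec R$ of $V$, with
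$R$ a domain.

Write the coaction as $f\mapsto\sum_i\delta_i(f)t^i$, and let $\nu(f)$ be the
degree of this polynomial. Then $\nu$ is additive on products, and
$\delta_j\delta_i=\binom{i+j}{i}\delta_{i+j}$. Hence
$\nu(\delta_i f)\leq\nu(f)-i$, with equality when $\binom{\nu(f)}{i}\neq0$ in
$\Bbbk$. In particular, leading coefficients lie in the ring of invariants
$R_0$. Choose $s\in R$ such that $\mu=\nu(s)$ is positive and minimal, and let
$u$ be its leading coefficient.

We claim that $\mu$ divides every $\nu(f)>0$. In characteristic zero $\mu=1$. In
characteristic $p$, let $p^e$ be the largest power of $p$ dividing $\nu(f)$.
Then $\delta_{\nu(f)-p^e}(f)$ has degree $p^e$, so $\mu\leq p^e$. The case $f=s$
shows that $\mu$ is a power of $p$, and the claim follows. Now if
$\nu(f)=i\mu>0$ and $f$ has leading coefficient $v$, then $u^if-vs^i$ has smaller
degree. Therefore $R[u^{-1}]=R_0[u^{-1}][s]$. This is a polynomial ring in $s$,
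since the powers of $s$ have distinct degrees.
\end{proof}

\begin{propn}\label{propn:cons}
Suppose that $Z$ collapses to a $\Bbbk$-point $L$, and let $Y$ be invariant. Put
$\epsilon=1$ if $L\in Y$ and $\epsilon=0$ otherwise.
\begin{enumerate}
\item In the Grothendieck ring of varieties, $[Y]\equiv\epsilon$ modulo
$[\Aff^1]$. If $\Bbbk=\mathbb F_q$, then
$\#Y(\mathbb F_q)\equiv\epsilon\pmod q$.
\item If $\Bbbk=\mathbb C$ and $i>0$, all the Hodge types $(a,b)$ that occur in
$H^i_c(Y,\mathbb Q)$ have $a\geq1$ and $b\geq1$.
\item If $\Bbbk$ has characteristic $p>0$ and $X$ is a projective scheme with
$X_{\mathrm{red}}=Z$, then Frobenius is nilpotent on $H^i(X,\mathcal O_X)$ for
all $i>0$.
\end{enumerate}
\end{propn}

\begin{proof}
Part (i) is immediate from Lemma~\ref{lemma:cyl}. For (ii), the Hodge types in
the compactly supported cohomology of any variety have $a,b\geq0$; apply
\cite[Th\'eor\`eme~8.2.4]{Del74} to a compactification and its boundary. Since
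$H^i_c(\Aff^1\times Y')=H^{i-2}_c(Y')(-1)$, the assertion holds for cylinders.
The long exact sequences of the filtration give it for $Y\smallsetminus\{L\}$,
and then for $Y$ when $i>0$.

For (iii), we may take $\Bbbk$ algebraically closed. The \'etale cohomology
$H^*_c(\Aff^1,\mathbb Z/p)$ vanishes, so by proper base change the same is true
for every cylinder. Hence $H^i(X,\mathbb Z/p)=H^i(Z,\mathbb Z/p)=0$ for $i>0$.
By the Artin--Schreier sequence, the dimension of $H^i(X,\mathbb Z/p)$ is that
of the largest subspace of $H^i(X,\mathcal O_X)$ on which Frobenius is
bijective.
\end{proof}

\begin{propn}\label{propn:berk}
If $Z$ collapses to a $\Bbbk$-point, then its Berkovich space $Z^{\an}$ over any
complete non-archimedean field containing $\Bbbk$ is contractible.
\end{propn}

\begin{proof}
By~\cite[Theorem~14.2.1]{HL16}, $Z^{\an}$ has the homotopy type of a finite
polyhedron $\Sigma$. So it suffices to prove that a continuous map
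$f:Z_j^{\an}\to\Sigma$ is null-homotopic whenever its restriction to
$Z_{j+1}^{\an}$ is. The space $Z_j^{\an}$ is compact Hausdorff and $\Sigma$ is a
Euclidean neighbourhood retract. By Tietze's theorem, $f$ is therefore
null-homotopic on some open neighbourhood $U$ of $Z_{j+1}^{\an}$. We show that
the identity of $Z_j^{\an}$ is homotopic to a map with image in $U$.

Let the action come from the representation $\gamma(t)=\sum_i t^i\Delta_i$ on a
space $W$. Fix a basis of $W$ and use the maximum norm. If $z\in Z_j^{\an}$ has
coordinate vector $w$ over its completed residue field, put
\[
\theta(z)=\max_{i\geq1}\|\Delta_iw\|/\|w\|.
\]
This function is continuous, and vanishes only over the fixed locus. By
compactness, $U$ contains $\{\theta\leq1/\rho\}$ for large $\rho$. For
$\rho\geq0$, let $H_\rho(z)$ be the point with coordinate vector $w'=\gamma(t)w$,
where polynomials in $t$ are given the Gauss seminorm of radius $\rho$. Then
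$H_\rho(z)$ is continuous in $(\rho,z)$, and $H_0$ is the identity. We have
$\|w'\|=\max_i\rho^i\|\Delta_iw\|$ and
$\Delta_e\Delta_i=\binom{i+e}{i}\Delta_{i+e}$, so for $\rho>0$
\[
\|\Delta_ew'\|\leq\max_i\rho^i\|\Delta_{i+e}w\|\leq\rho^{-e}\|w'\|.
\]
Thus $\theta\circ H_\rho\leq1/\rho$ for $\rho\geq1$.
\end{proof}

\begin{example}[A Hilbert scheme that does not collapse to a point]
\label{ex:triangle}
Let $R=\Bbbk[x,y,z]/(x^2,y^2,z^2)$, with $\operatorname{char}\Bbbk\neq2$. All
Hilbert functions of $R$-ideals are attained by lexicographic
ideals~\cite{CL69}. Consider the ideals with $|I_1|=1$, $|I_2|=2$ and $|I_3|=1$.
Multiplication by a non-zero form $ax+by+cz$, from $R_1$ to $R_2$, has rank at
least two and determinant $\pm2abc$. So these ideals are parametrized by the
triangle $abc=0$ in $\PP^2$. It is a connected union of rational curves, but it
has $3q$ points over $\mathbb F_q$, and its $H^1$ is non-zero, of type $(0,0)$.
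\end{example}

\section{Quot schemes}\label{sec:quot}

We now construct the collapses. Ideals are treated first, and the other modules
are reduced to them by a filtration.

\begin{notation}\label{not:ops}
An \emph{operator} on $F$ is a homogeneous $\Bbbk$-linear endomorphism; elements
of $S$ are regarded as multiplication operators. For $Q=Q(F,h)$ and a set $\cS$
of operators, $Q^{\cS}$ is the closed subvariety of those $M$ with
$TM\subseteq M$ for all $T\in\cS$. For $\alpha\in\mathbb N^n$, write
$|\alpha|=\sum_i\alpha_i$, and define $\partial^{(\alpha)}$ on $S$ by
$\partial^{(\alpha)}\mathbf x^\beta=\binom{\beta}{\alpha}\mathbf x^{\beta-\alpha}$.
If $\varepsilon_i$ is the $i$th unit vector, then
$\partial^{(\varepsilon_i)}=\partial_i$ and
\[
[\partial^{(\alpha)},x_i]=\partial^{(\alpha-\varepsilon_i)},
\]
where the right side is zero if $\alpha_i=0$.
\end{notation}

\begin{defn}\label{defn:filt}
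An \emph{operator filtration} on $F$ is a chain
$\cE^1\supseteq\cE^2\supseteq\cdots$ of sets of operators of non-negative degree
such that:
\begin{enumerate}
\item the elements of $\cE^a$ of each degree form a vector space, and $\cE^a$ is
closed under multiplication by the $x_i$ on either side;
\item $\cE^a\cE^b\subseteq\cE^{a+b}$;
\item for each $d$, the elements of $\cE^a$ of degree zero vanish on $F_d$ when
$a\gg0$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:main}
Let $F$ be a finitely generated graded free $S$-module, or one of the modules
$B^m_r$. If $Q(F,h)$ is not empty, then it contains a lexicographic submodule
$L$ and collapses to $\{L\}$. When $F$ is free, all the actions can be chosen to
preserve types.
\end{thm}

The basic step is Lemma~\ref{lemma:action}, which says the following. Let
$\cE^{a+1}\subseteq\cS\subseteq\cE^1$, and let $D\in\cE^a$ have degree zero. If
the commutators $[D,x_i]$ preserve every point of $Q^{\cS}$, then $Q^{\cS}$
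collapses to $Q^{\cS\cup\{D\}}$. We shall apply it along infinite lists of
operators. This is harmless, because a descending chain of closed subvarieties
is eventually constant.

We call a submodule $M$ \emph{comparable} with a submodule $K$ if, for each $d$,
either $M_d\subseteq K_d$ or $M_d\supseteq K_d$.

\begin{notation}\label{not:ideals}
In the next two lemmas, $n\geq2$, $x=x_1$ and $\bar S=\Bbbk[x_2,\ldots,x_n]$.
The module $F$ is $S$ or $(x_1,\ldots,x_m)$ with $m\geq1$, and $Q=Q(F,h)$ is not
empty. We assume that $h\neq0$ and that the least $c$ with $h(c)\neq0$ is
positive; otherwise $Q$ is a point. All exponents $\alpha$ have $\alpha_1=0$.
The operators $\sum_\alpha g_\alpha\partial^{(\alpha)}$, $g_\alpha\in S$, span
an algebra in which $x$ is central. Let $\cE^a$ consist of those of non-negative
degree with all $g_\alpha\in x^aS$. As $xS\subseteq F$, this is an operator
filtration on $F$.
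\end{notation}

\begin{lemma}\label{lemma:ideals}
The variety $Q$ collapses to $Q^{\cE^1}$, and the points of $Q^{\cE^1}$ contain
$x^c$. If $F=S$, the actions preserve types.
\end{lemma}

\begin{proof}
The group $\Ga^{n-1}$ acts linearly on $Q$, preserving types, by the changes of
coordinates $x_i\mapsto x_i+t_ix$ for $i\geq2$. The corresponding operator on
$S$ is $\sum_\alpha\mathbf t^\alpha T_\alpha$, where
$T_\alpha=x^{|\alpha|}\partial^{(\alpha)}$. So the fixed locus is $Q^{\cT}$, with
$\cT=\{T_\alpha:\alpha\neq0\}\subseteq\cE^1$, and $Q$ collapses to it.

Let $I\in Q^{\cT}$ and $0\neq f\in I_c$. Choose a monomial $x^b\mathbf x^\alpha$
of $f$ with $b$ minimal. Then $T_\alpha f$ is a non-zero scalar multiple of
$x^c$. Hence $x^c\in I$, and $Q^{\cT}=Q^{\cT\cup\cE^c}$. It remains to collapse
$Q^{\cT\cup\cE^{a+1}}$ to $Q^{\cT\cup\cE^a}$, for $1\leq a<c$.

List, in order of non-decreasing $|\alpha|$, the operators
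\[
D=x^au\,\partial^{(\alpha)},\qquad
u\neq1\text{ a monomial of }\bar S,\quad|\alpha|=a+\deg u.
\]
Fix one of them, and let $\cS$ be the union of $\cT$, $\cE^{a+1}$ and its
predecessors. Write $u=x_ju'$, so that $D=x_jD'$ with
$D'=x^au'\partial^{(\alpha)}$. The commutator
$[D',x_i]=x^au'\partial^{(\alpha-\varepsilon_i)}$, if non-zero, lies in $\cT$
when $u'=1$, and is a predecessor of $D$ otherwise. So $[D',x_i]$, and with it
$[D,x_i]=x_j[D',x_i]$, preserves every point of $Q^{\cS}$. By
Lemma~\ref{lemma:action}, $Q^{\cS}$ collapses to $Q^{\cS\cup\{D\}}$. If $F=S$,
then $D^cS\subseteq x^cS\subseteq I$ for all $I\in Q^{\cS}$, and
Lemma~\ref{lemma:type} shows that types are preserved.

Finally, modulo $\cE^{a+1}$, the set $\cE^a$ is spanned by the operators
$x^au\,\partial^{(\alpha)}$ with $u$ a monomial of $\bar S$ and
$a+\deg u\geq|\alpha|$. Such an operator is a monomial times $T_\alpha$ if
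$|\alpha|\leq a$, and a monomial times a listed operator otherwise. So the list
takes us to $Q^{\cT\cup\cE^a}$.
\end{proof}

\begin{lemma}\label{lemma:coeff}
There are functions $h_0,\ldots,h_{c-1}$ such that
$(I^{(b)})_b\mapsto x^cS\oplus\bigoplus_{b<c}x^bI^{(b)}$ is an isomorphism
\[
Q(F\cap\bar S,h_0)\times\prod_{b=1}^{c-1}Q(\bar S,h_b)\longrightarrow Q^{\cE^1},
\]
where the factors parametrize ideals of $\bar S$. If all the $I^{(b)}$ are
lexicographic, then so is their image $I$. The types of the $I^{(b)}$ determine
the type of $I$.
\end{lemma}

\begin{proof}
We first show that $I\in Q$ lies in $Q^{\cE^1}$ if and only if it is comparable
with all the ideals $x^bS$. Let $0\neq f\in I_d$, and let $x^b\mathbf x^\alpha$ be
a monomial of $f$ with $b$ minimal. Then $\partial^{(\alpha)}f$ is a non-zero
scalar multiple of $x^b$. If $I\in Q^{\cE^1}$, apply the operators
$xg\,\partial^{(\alpha)}$, $g\in S_{d-b-1}$, to get
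$(x^{b+1}S)_d\subseteq I$. This proves comparability. Conversely, let $I$ be
comparable with all the $x^bS$, and let $T\in\cE^1$ have degree $e$. Since
$x_n^ef\in I\smallsetminus x^{b+1}S$, we have $Tf\in(x^{b+1}S)_{d+e}\subseteq I$.

Thus, for $I\in Q^{\cE^1}$, each $I_d$ lies between $(x^{b+1}S)_d$ and
$(x^bS)_d$ for some $b$. Hence $I=\bigoplus_bx^bI^{(b)}$, where the $I^{(b)}$ are
ideals of $\bar S$ whose Hilbert functions $h_b$ depend only on $h$. Moreover,
$I^{(b)}=\bar S$ exactly when $b\geq c$. At least one such $I$ exists, by
Lemma~\ref{lemma:ideals} and Remark~\ref{rem:basic}(i). If $I^{(b)}_e\neq0$, then
$I^{(b)}_{e+1}\neq0$, so $I$ contains $(x^{b+1}S)_{b+e+1}$. Therefore
\[
h_b(e)\neq0\quad\Longrightarrow\quad h_{b+1}(e)=|\bar S_e|.
\]
It follows that \emph{any} ideals with the Hilbert functions $h_b$ form an
increasing chain. They therefore define an ideal of $S$ with Hilbert function
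$h$, comparable with all the $x^bS$. This ideal lies in $F$ exactly when
$I^{(0)}\subseteq F\cap\bar S$. The map in the statement is thus bijective. It is
induced by closed embeddings of products of Grassmannians, so it is an
isomorphism. The assertion on lexicographic ideals is clear.

As $x$ is nilpotent on $S/I$, the local cohomology of $S/I$ can be computed over
$\bar S$, where $S/I=\bigoplus_{b<c}(\bar S/I^{(b)})(-b)$. For the Betti numbers,
put $J_b=I\cap x^bS$, so that $J_0=I$ and $J_c=x^cS$, and consider
\[
0\longrightarrow J_{b+1}\longrightarrow J_b\longrightarrow I^{(b)}(-b)
\longrightarrow0,\qquad b<c.
\]
Suppose that $I^{(b)}(-b)$ is non-zero, with initial degree $d$. Then
$d\geq b+1$, and $x^{b+1}S/J_{b+1}$ vanishes in degrees at least $d$. So
$\Tor^S_{i-1}(\Bbbk,J_{b+1})$ lives in degrees less than $d+i$, whereas
$\Tor^S_i(\Bbbk,I^{(b)}(-b))$ lives in degrees at least $d+i$. The connecting
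maps vanish, and the Betti numbers are additive. Finally, since $x$ annihilates
the $S$-module $I^{(b)}$,
\[
\Tor^S_i(\Bbbk,I^{(b)})\cong\Tor^{\bar S}_i(\Bbbk,I^{(b)})\oplus
\Tor^{\bar S}_{i-1}(\Bbbk,I^{(b)})(-1).\qedhere
\]
\end{proof}

\begin{example}
The ideal $I=(x_1,x_2)^2$ of $\Bbbk[x_1,x_2,x_3]$ is Borel-fixed. For
$D=x_1x_3\partial^{(0,2,0)}$ we have $(1+tD)I=(x_1^2,x_1x_2,x_2^2+tx_1x_3)$. As
$t\to\infty$, this tends to the lexicographic ideal
$(x_1^2,x_1x_2,x_1x_3,x_2^3)$.
\end{example}

\begin{lemma}\label{lemma:split}
Let $Q=Q(F,h)$, and let $K\subseteq F$ be generated by homogeneous elements
$w_1,\ldots,w_s$. Suppose that $K$ is the common kernel of finitely many
homogeneous $S$-linear maps $\pi_j:F\to S$, and that the operators
$w_i\pi_j:v\mapsto\pi_j(v)w_i$ have degree at most one. Let $\cE^1$ be the set of
operators of non-negative degree that vanish on $K$ and have image in $K$. Let
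$\cS\subseteq\cE^1$ be such that every $w_i\pi_j$ of degree one preserves all the
points of $Q^{\cS}$. Then:
\begin{enumerate}
\item $Q^{\cS}$ collapses to $Q^{\cE^1}$, which is the locus of submodules
comparable with $K$.
\item The map $M\mapsto(M\cap K,(M+K)/K)$ identifies $Q^{\cE^1}$, if it is not
empty, with $Q(K,h')\times Q(F/K,h-h')$, where $h'(d)=\min\{h(d),|K_d|\}$.
\item If $F$ is free and all the $w_i\pi_j$ have degree at most zero, the actions
in {\upshape(i)} preserve types.
\end{enumerate}
\end{lemma}

\begin{proof}
Setting $\cE^a=0$ for $a\geq2$ gives an operator filtration. List, in order of
non-decreasing $|\alpha|$, the operators of degree zero of the form
\[
D:v\longmapsto u\,\partial^{(\alpha)}(\pi_jv)\,w_i,\qquad
u\text{ a monomial},\quad\alpha\in\mathbb N^n.
\]
If $u=1$, then $|\alpha|=\deg(w_i\pi_j)\leq1$, so each $[D,x_l]$ is zero or an
operator $w_i\pi_j$ of degree one. If $u\neq1$, removing a variable from $u$
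writes $D$ as that variable times an operator $D'$, and each $[D',x_l]$ is zero
or a predecessor of $D$. Lemma~\ref{lemma:action} therefore applies all along
the list. Under the hypothesis of (iii), $u=1$ forces $\alpha=0$, and then $D$
is $S$-linear. As $D^2=0$, Lemma~\ref{lemma:type} gives (iii).

Suppose that $M$ is preserved by all the listed operators, and let
$v\in M_d\smallsetminus K$. Choose $j$ with $\pi_jv\neq0$, and a monomial
$\mathbf x^\alpha$ of $\pi_jv$. Then $\partial^{(\alpha)}(\pi_jv)$ is a non-zero
scalar, so $M$ contains every $uw_i$ of degree $d$. Hence $M$ is comparable with
$K$. Conversely, let $M$ be comparable with $K$. The module $F/K$ is
torsion-free, so $M_d\not\subseteq K$ implies $M_{d+e}\not\subseteq K$, and thus
$K_{d+e}\subseteq M$, for all $e\geq0$. Hence $M\in Q^{\cE^1}$. This proves~(i).

For (ii), take any $(M',M'')$ in the product. Let $M_d$ be $M'_d$ if $M''_d=0$,
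and the preimage of $M''_d$ otherwise. Since $M''_d\neq0$ implies
$M''_{d+1}\neq0$, this defines a submodule. We obtain the inverse map, which is
induced by closed embeddings of Grassmannians.
\end{proof}

\begin{lemma}\label{lemma:koszul}
Let $1\leq r<m\leq n$, $F=B^m_r$ and $K=B^{m-1}_r$. Then $Q=Q(F,h)$ collapses to
the locus of submodules comparable with $K$, and this locus is described by
Lemma~\ref{lemma:split}{\upshape(ii)}.
\end{lemma}

\begin{proof}
Let $\cE^1$ be as in Lemma~\ref{lemma:split}. Below, $A$ and $B$ are subsets of
$\{1,\ldots,m-1\}$, and $i<m$. For $v\in F$, the element $w=\iota_B\iota_mv$ is a
cycle of $C^{m-1}$, and it vanishes if $v\in K$. When $\#A=\#B+2$, define
\[
N_{A,B}\,v=\kappa(e_Aw)=\kappa(e_A)\,w,\qquad
D_{A,B,i}\,v=\kappa(e_A\,\partial_iw).
\]
These operators belong to $\cE^1$ and have degrees one and zero, respectively.
Also $[D_{A,B,i},x_l]$ equals $N_{A,B}$ if $l=i$, and is zero otherwise.

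Let $\cS_0=\{N_{A,\emptyset}:\#A=2\}$. The group $\Ga^{m-1}$ acts on the algebra
$C^m$ by
\[
x_m\mapsto x_m+\sum_{b<m}t_bx_b,\qquad e_m\mapsto e_m+\sum_{b<m}t_be_b,
\]
fixing the other generators. This action commutes with $\kappa$, so it induces a
linear action on $Q$. It also commutes with $\iota_m$ and fixes each
$\kappa(e_A)$, so it preserves $Q^{\cS_0}$. A fixed submodule is preserved by the
coefficient of $t_b$, namely $E_b=x_b\partial_m+e_b\iota_m$. For $a<b<m$,
\[
x_aE_b-x_bE_a=(x_ae_b-x_be_a)\iota_m=N_{\{a,b\},\emptyset}.
\]
Hence the fixed points lie in $Q^{\cS_0}$, and $Q$ collapses to $Q^{\cS_0}$ by
Remark~\ref{rem:basic}(iii).

Put $\cS_{s+1}=\cS_s\cup\{D_{A,B,i}:\#B=s\}$. Assume inductively that the points
of $Q^{\cS_s}$ are preserved by all the $N_{A,B}$ with $\#B=s$. By
Lemma~\ref{lemma:action}, $Q^{\cS_s}$ collapses to $Q^{\cS_{s+1}}$. Now let
$\#B=s$, $i\notin B$ and $\#A=s+3$, and write
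$\kappa(e_A)=\sum_{a\in A}\sigma_ax_ae_{A\smallsetminus\{a\}}$ with
$\sigma_a=\pm1$. From $\partial_i\kappa-\kappa\partial_i=\iota_i$ and
$\kappa w=0$ we get $\kappa\partial_iw=-\iota_iw$. Therefore
\[
\sum_{a\in A}\sigma_ax_a\,D_{A\smallsetminus\{a\},B,i}\,v
=\kappa\bigl(\kappa(e_A)\,\partial_iw\bigr)
=\pm\kappa(e_A)\,\iota_iw=\pm N_{A,B\cup\{i\}}\,v.
\]
So the inductive assumption holds for $s+1$.

For $s=r-1$, the elements $w_A=\kappa(e_A)$ with $\#A=r+1$ generate $K$. The maps
$\pi_B=\iota_B\iota_m:F\to S$ with $\#B=r-1$ have common kernel $K$, and
$w_A\pi_B=N_{A,B}$. Apply Lemma~\ref{lemma:split} with $\cS=\cS_{r-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use Remark~\ref{rem:basic}(i) and (ii) throughout. First let $F$ be $S$ or
$B^m_0$, and argue by induction on $n$. If $n=1$ or $F=0$, a submodule is
determined by its Hilbert function and is lexicographic. If $n\geq2$,
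Lemmas~\ref{lemma:ideals} and~\ref{lemma:coeff} collapse $Q(F,h)$ to a product of
non-empty varieties of the same kind over $\bar S$. Collapsing the factors one at
a time, we reach the lexicographic ideal. For $F=S$, the same lemmas show that
types are preserved.

Next let $F$ be free of rank at least two, with a basis as in
Definition~\ref{defn:lex}. Apply Lemma~\ref{lemma:split} with $K=Sf_1$, with the
coordinates $\pi_j$ for $j\geq2$, and with $\cS=\{0\}$. This is allowed because
$f_1\pi_j$ has degree $\deg f_1-\deg f_j\leq0$. A submodule comparable with $K$
is the direct sum of its intersections with $K$ and with
$\bigoplus_{j\geq2}Sf_j$, so its type is determined by theirs. Now use induction
on the rank.

Finally let $F=B^m_r$ with $1\leq r<m$. Use Lemma~\ref{lemma:koszul}, the
sequence~\eqref{eq:koszul}, and induction on $m$.

In the last two cases the ordered basis of $F$ begins with that of $K$, and its
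remaining elements map, in order and up to sign, to the basis of $F/K$. Hence
the point that we reach is lexicographic.
\end{proof}

\subsection*{Split bundles and differential forms}

We can now answer the questions of the introduction. Hilbert schemes are the
case $\mathcal F=\mathcal O_\PP$ below, and the tangent bundle is the case
$\mathcal F=\Omega^{n-2}_\PP(n)$.

\begin{thm}\label{thm:sheaves}
Let $\mathcal F$ be a direct sum of line bundles on $\PP$, or a twist of some
$\Omega^r_\PP$. Suppose that $X=\Quot^P(\mathcal F)$ is not empty. Then:
\begin{enumerate}
\item $X$ is geometrically connected. The complement of one point in
$X_{\mathrm{red}}$ is a finite disjoint union of locally closed cylinders.
\item $[X]\equiv1$ modulo $[\Aff^1]$. If $\Bbbk=\mathbb F_q$, then
$\#X(\mathbb F_q)\equiv1\pmod q$.
\item If $\Bbbk=\mathbb C$ and $i>0$, then $H^i(X,\mathbb Q)$ has no component of
Hodge type $(a,0)$ or $(0,a)$, for any $a\geq0$.
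\item In positive characteristic, Frobenius is nilpotent on
$H^i(X,\mathcal O_X)$ for all $i>0$.
\item The Berkovich space of $X$ over any complete non-archimedean field
containing $\Bbbk$ is contractible.
\end{enumerate}
\end{thm}

\begin{proof}
By~\eqref{eq:quot} and Theorem~\ref{thm:main}, $X_{\mathrm{red}}$ collapses to a
$\Bbbk$-point. Apply Remark~\ref{rem:basic}(i), Lemma~\ref{lemma:cyl}, and
Propositions~\ref{propn:cons} and~\ref{propn:berk}.
\end{proof}

\begin{remark}
Lemma~\ref{lemma:split} also covers many direct sums. The module $B^n_r(a)$ is
generated in degree $r+1-a$, and $B^n_s(b)$ embeds in a free module generated in
degree $s-b$. If $r+1-a\leq s-b$, the lemma applies to their direct sum, with
$K=B^n_r(a)$ and $\cS=\{0\}$. So Theorem~\ref{thm:sheaves} holds for
$\Omega^r_\PP(a)\oplus\Omega^s_\PP(b)$ as well.
\end{remark}

\subsection*{Betti numbers and local cohomology}

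Let $F$ be free. The numbers that make up the type are upper semicontinuous on
$Q(F,h)$; for local cohomology, use local duality. Only finitely many types
occur, by generic flatness of the Tor and Ext modules of the universal family
and Noetherian induction. So the submodules of a given type form a locally
closed subvariety.

\begin{thm}\label{thm:strata}
Let $F$ be free, and let $Y\subseteq Q(F,h)$ be a locally closed subvariety,
membership in which depends only on the type. Then {\upshape(i)} and
{\upshape(ii)} of Proposition~\ref{propn:cons} hold for $Y$, with $L$ the
lexicographic submodule. In particular, the number of graded submodules of $F$
over $\mathbb F_q$ with a given Betti table is $1$ modulo $q$ if the table is that
of a lexicographic submodule, and is divisible by $q$ otherwise.
\end{thm}

\begin{proof}
The actions of Theorem~\ref{thm:main} preserve types, so $Y$ is invariant. For
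the last assertion, note that a Betti table determines $h$, and sum over the
types with that table.
\end{proof}

\begin{remark}
By semicontinuity, the numbers in the type can only increase on passing from an
orbit to its limit point. Thus Theorem~\ref{thm:main} contains the extremality of
lexicographic submodules for Betti numbers~\cite{Big93,Hul93,Par96} and for local
cohomology~\cite{Sba01}.
\end{remark}

\subsection*{A Macaulay theorem for Koszul cycles}

The existence of the point $L$ in Theorem~\ref{thm:main} classifies the Hilbert
functions of submodules of the syzygy modules of $\Bbbk$.

\begin{thm}\label{thm:macaulay}
Every graded submodule of $B^n_r$ has the Hilbert function of a lexicographic
submodule. In particular, among the subspaces $V\subseteq(B^n_r)_d$ of a given
dimension, the span of an initial segment minimizes $|S_1V|$.
\end{thm}

\begin{proof}
The first assertion is part of Theorem~\ref{thm:main}. For the second, apply it
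to the submodule generated by $V$.
\end{proof}

\begin{remark}
For $r=0$ this is Macaulay's theorem. For $d=r+1$, let $V$ be spanned by the
$\kappa(e_A)$, where $A$ runs through a family $\mathcal A$ of $(r+1)$-sets. By
exactness of the Koszul complex, $n|V|-|S_1V|$ is the number of $(r+2)$-sets all
of whose $(r+1)$-subsets lie in $\mathcal A$. That colexicographic initial
segments maximize this number is the Kruskal--Katona theorem.
\end{remark}

\section{Differential operators}\label{sec:ops}

Here we prove the two lemmas that produced the actions above. From
Section~\ref{sec:quot} we need only Notation~\ref{not:ops} and
Definition~\ref{defn:filt}. Fix an operator filtration $\cE^\bullet$ on $F$, an
integer $a\geq1$, a set $\cS$ with $\cE^{a+1}\subseteq\cS\subseteq\cE^1$, and an
operator $D\in\cE^a$ of degree zero. Put $Q=Q(F,h)$ and $g_t=1+tD$. Since $D$ is
nilpotent on each $F_d$, the operator $g_t$ is invertible, with inverse
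$\sum_{l\geq0}(-tD)^l$.

\begin{lemma}\label{lemma:action}
Suppose that every $[D,x_i]$ preserves all the points of $Q^{\cS}$. Then
$(t,M)\mapsto g_tM$ is a linear action of $\Ga$ on $Q^{\cS}$, with fixed locus
$Q^{\cS\cup\{D\}}$.
\end{lemma}

\begin{proof}
Let $M\in Q^{\cS}$. An operator $T$ preserves $g_tM$ if and only if
\[
g_t^{-1}Tg_t=T+t[T,D]+t\sum_{l\geq1}(-tD)^l[T,D]
\]
preserves $M$. If $T=x_i$, the first two terms preserve $M$ by hypothesis. The
others lie in $\cE^{a+1}$, because $[x_i,D]\in\cE^a$. Hence $g_tM$ is a
submodule, and it has Hilbert function $h$. If $T\in\cS$, then
$[T,D]\in\cE^{a+1}$, and again every term preserves $M$. So $g_tM\in Q^{\cS}$.

The operator
\[
g_{s+t}^{-1}g_sg_t=1+st\sum_{l\geq0}(-s-t)^lD^{l+2}
\]
preserves $M$, since $D^{l+2}\in\cE^{a+1}$. It is unipotent, so it has
determinant one on each $M_d$. Embed $Q$ in the projective space of
$\bigotimes_{d\leq N}\bigwedge^{h(d)}F_d$, with $N\gg0$, and let $W$ be the linear
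span of $Q^{\cS}$. The automorphisms induced by the $g_t$ depend polynomially on
$t$ and preserve $W$. We have just seen that $g_{s+t}^{-1}g_sg_t$ fixes the
Pl\"ucker vector of each $M\in Q^{\cS}$, so it is the identity on $W$. Thus $W$ is
a representation of $\Ga$, and the action on $Q^{\cS}$ is linear. Finally, for
$t\neq0$ we have $g_tM=M$ if and only if $DM\subseteq M$.
\end{proof}

\begin{lemma}\label{lemma:type}
In the situation of Lemma~\ref{lemma:action}, let $F$ be free and
$M\in Q^{\cS}$. Suppose that $D$ is a differential operator, and that
$D^cF\subseteq M$ for some $c$. Suppose also that either $D$ is $S$-linear, or
$D=x_jD'$, where each $[D',x_i]$ belongs to $\cE^a$ and preserves $M$. Then
$g_tM$ and $M$ have the same type.
\end{lemma}

\begin{proof}
If $D$ is $S$-linear, then $g_t$ is an automorphism of the module $F$. So assume
that $D=x_jD'$.

The map $g_t$ induces a bijection $F/M\to F/g_tM$ of degree zero. It is a
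differential operator, and so is its inverse, which is induced by
$\sum_{l<c}(-tD)^l$. Differential operators extend uniquely to localizations,
compatibly with composition~\cite[\S16.8]{EGA}. Hence the \v Cech complexes of
$F/M$ and $F/g_tM$ on $x_1,\ldots,x_n$ are isomorphic as complexes of graded
vector spaces. So their local cohomology modules have the same Hilbert
functions.

For the Betti numbers, put $\Lambda=\bigwedge(e_1,\ldots,e_n)$, and consider the
Koszul complex $\Lambda\otimes F$, with differential
$\kappa=\sum_i\iota_i\otimes x_i$. Let $\eta=e_j\otimes D'$, where $e_j$ acts by
left multiplication. Then $\Phi=\kappa\eta+\eta\kappa$ is a chain map of degree
zero. From $\iota_ie_j+e_j\iota_i=\delta_{ij}$ we get
\[
\Phi=1\otimes D+\Theta,\qquad\text{where}\quad
\Theta=\sum_ie_j\iota_i\otimes[D',x_i].
\]
The entries of $\Phi$ lie in $\cE^a$, so $\Phi$ is nilpotent in each degree, and
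$1+t\Phi$ is an automorphism of the complex $\Lambda\otimes F$. Moreover,
\[
(1\otimes g_t)^{-1}(1+t\Phi)=1+t\,(1\otimes g_t^{-1})\,\Theta.
\]
The right side preserves $\Lambda\otimes M$, because $[D',x_i]$ preserves $M$ and
$D^l[D',x_i]\in\cE^{a+1}$ for $l\geq1$. Hence $1+t\Phi$ maps $\Lambda\otimes M$
into $\Lambda\otimes g_tM$, and onto it by a comparison of dimensions. These two
complexes compute $\Tor^S(\Bbbk,M)$ and $\Tor^S(\Bbbk,g_tM)$.
\end{proof}

\begin{thebibliography}{BCR05}

\bibitem[BB73]{BB73} A.~Bia\l ynicki-Birula, \emph{On fixed point schemes of
actions of multiplicative and additive groups}, Topology \textbf{12} (1973),
99--103.

\bibitem[BCR05]{BCR05} A.~M. Bigatti, A.~Conca, and L.~Robbiano, \emph{Generic
initial ideals and distractions}, Comm. Algebra \textbf{33} (2005), 1709--1732.

\bibitem[Big93]{Big93} A.~M. Bigatti, \emph{Upper bounds for the Betti numbers of
a given Hilbert function}, Comm. Algebra \textbf{21} (1993), 2317--2334.

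\bibitem[CK13]{CK13} G.~Caviglia and M.~Kummini, \emph{Poset embeddings of Hilbert
functions}, Math. Z. \textbf{274} (2013), 805--819.

\bibitem[CL69]{CL69} G.~F. Clements and B.~Lindstr\"om, \emph{A generalization of
a combinatorial theorem of Macaulay}, J. Combinatorial Theory \textbf{7} (1969),
230--238.

\bibitem[Del74]{Del74} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math.
IH\'ES \textbf{44} (1974), 5--77.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie
alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES \textbf{32} (1967).

\bibitem[Esn03]{Esn03} H.~Esnault, \emph{Varieties over a finite field with
trivial Chow group of $0$-cycles have a rational point}, Invent. Math.
\textbf{151} (2003), 187--191.

\bibitem[Fog68]{Fog68} J.~Fogarty, \emph{Algebraic families on an algebraic
surface}, Amer. J. Math. \textbf{90} (1968), 511--521.

\bibitem[FPS24]{FPS24} G.~Farkas, R.~Pandharipande, and A.~Sammartano,
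\emph{Irrational components of the Hilbert scheme of points}, arXiv:2405.11997.

\bibitem[Got90]{Got90} G.~Gotzmann, \emph{Einfacher Zusammenhang der
Hilbertschemata von Kurven im komplex-projektiven Raum}, Invent. Math.
\textbf{99} (1990), 655--675.

\bibitem[Har66]{Har66} R.~Hartshorne, \emph{Connectedness of the Hilbert scheme},
Publ. Math. IH\'ES \textbf{29} (1966), 5--48.

\bibitem[HL16]{HL16} E.~Hrushovski and F.~Loeser, \emph{Non-archimedean tame
topology and stably dominated types}, Annals of Mathematics Studies, vol.~192,
Princeton University Press, 2016.

\bibitem[Hor69]{Hor69} G.~Horrocks, \emph{Fixed point schemes of additive group
actions}, Topology \textbf{8} (1969), 233--242.

\bibitem[HS04]{HS04} M.~Haiman and B.~Sturmfels, \emph{Multigraded Hilbert
schemes}, J. Algebraic Geom. \textbf{13} (2004), 725--769.

\bibitem[Hu09]{Hu09} W.~Hu, \emph{On additive invariants of actions of additive
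and multiplicative groups}, arXiv:0912.0563.

\bibitem[Hul93]{Hul93} H.~A. Hulett, \emph{Maximum Betti numbers of homogeneous
ideals with a given Hilbert function}, Comm. Algebra \textbf{21} (1993),
2335--2350.

\bibitem[Hul95]{Hul95} H.~A. Hulett, \emph{A generalization of Macaulay's
theorem}, Comm. Algebra \textbf{23} (1995), 1249--1263.

\bibitem[Mac27]{Mac27} F.~S. Macaulay, \emph{Some properties of enumeration in the
theory of modular systems}, Proc. London Math. Soc. \textbf{26} (1927), 531--555.

\bibitem[Miy78]{Miy78} M.~Miyanishi, \emph{Curves on rational and unirational
surfaces}, Tata Institute of Fundamental Research, Bombay, 1978.

\bibitem[Par96]{Par96} K.~Pardue, \emph{Deformation classes of graded modules and
maximal Betti numbers}, Illinois J. Math. \textbf{40} (1996), 564--585.

\bibitem[PS05]{PS05} I.~Peeva and M.~Stillman, \emph{Connectedness of Hilbert
schemes}, J. Algebraic Geom. \textbf{14} (2005), 193--211.

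\bibitem[Ram26]{Ram26} R.~Ramkumar, \emph{Quot schemes on projective space},
arXiv:2611.34844.

\bibitem[Ree95]{Ree95} A.~Reeves, \emph{The radius of the Hilbert scheme},
J. Algebraic Geom. \textbf{4} (1995), 639--657.

\bibitem[RS97]{RS97} A.~Reeves and M.~Stillman, \emph{Smoothness of the
lexicographic point}, J. Algebraic Geom. \textbf{6} (1997), 235--246.

\bibitem[Sba01]{Sba01} E.~Sbarra, \emph{Upper bounds for local cohomology for
rings with given Hilbert function}, Comm. Algebra \textbf{29} (2001), 5383--5409.

\bibitem[Vak06]{Vak06} R.~Vakil, \emph{Murphy's law in algebraic geometry:
badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\end{thebibliography}

\end{document}
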